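\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\tK}{\mathsf{K}}
\newcommand{\tM}{\mathsf{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Hyperbolic links with identical Jones polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every link shares its Jones polynomial with hyperbolic links of arbitrarily large volume. In particular, infinitely many hyperbolic knots have Jones polynomial $1$.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

We prove that every oriented link has the same Jones polynomial as hyperbolic links of arbitrarily large volume (theorem \ref{thm:main}). Thus the Jones polynomial detects no link at all, and the question of whether it detects the unknot \cite{Jones} has a negative answer, even when satellite knots are excluded.

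Operations that change a knot while fixing its polynomial have long been studied with this question in mind \cite{APR,Kanenobu,Rolfsen,Watson2006}, and Watson showed that a twisting operation of this kind can fix Khovanov homology too \cite{Watson2007}. Nontrivial links with the polynomial of an unlink were found by Eliahou, Kauffman and Thistlethwaite \cite{EKT}. There are nontrivial knots whose polynomial is $1$ modulo $2^r$ \cite{EF}, and Ren recently found an annular knot whose bracket does not attain its wrapping number \cite{Ren}. In the other direction, Khovanov homology detects the unknot \cite{KM}, and so does the Jones polynomial up to $24$ crossings \cite{TS}. The preprint \cite{CC} asserts that the Jones polynomial always does; theorem \ref{thm:main} contradicts that assertion.

Section \ref{Notation} sets up the topological tool. It combines theorems of Kawauchi and Myers to make a tangle hyperbolic by a change that disappears under prescribed fillings. Section \ref{Example} applies it to tangles with four ends, where it lets us multiply coefficients of brackets. Section \ref{Construction} applies it to tangles with six ends, where it lets us add ratios of coefficients, up to an error that we cannot compute. A binary tree of such additions of depth $k$ has $2^k$ adjustable terms, whereas the error is only the $k$th power of a fixed polynomial. In section \ref{Proof} we show that this leaves enough room to cancel the error exactly. The theorems are deduced in section \ref{Examples}, including a combination with Watson's twisting: the Jones polynomial of any knot is realized by infinitely many hyperbolic knots with identical mod $2$ Khovanov homology (theorem \ref{thm:kh}). Section \ref{Remark} records the limits of the method.

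\section{Notation}\label{Notation}

\subsection{Brackets.}
Tangles are framed and unoriented unless we say otherwise. We use the Kauffman bracket in the variable $A$, with the empty link worth $1$ and a circle worth $\delta=-A^2-A^{-2}$. Put
\[ s=-A^4,\qquad R=\bZ[s^{\pm1}],\qquad \bar f(s)=f(s^{-1}). \]
Note that $\delta=0$ exactly when $s=1$. The skein module over $\bQ(A)$ of a ball with marked boundary points has the crossingless matchings as a basis, and gluing two balls gives a nondegenerate pairing (see \cite{Lickorish}). We use the same symbol for a tangle and its class.

Draw a four-ended tangle with two ends on top and two below. Let $I$ be the pair of vertical arcs, let $E$ be the cap and cup, and let $P=I-E/\delta$. Capping $P$ above or below gives zero, and $P$ spans the orthogonal complement of $E$. The tangle $H_n$ with $n$ vertical half twists can be framed so that
\begin{equation}\label{eq:twist}
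H_n=E/\delta+s^nP=I+(s^n-1)P.
\end{equation}
A tangle is \emph{split along} a curve in the boundary sphere if that curve bounds a disc in the ball that misses the tangle. So $E$ is split along the curve $\eta$ separating top from bottom, and $I$ is split along the curve $\iota$ separating left from right.

\subsection{Templates.}
Let $N$ be $S^3$ with the interiors of one or more disjoint balls removed. A \emph{template} is a framed proper $1$-manifold $G\subset N$ meeting each boundary sphere in four or six points. Filling all the balls with tangles gives a link. If one sphere is designated as the \emph{output}, then filling the others (the \emph{inputs}) gives a tangle. In this way $G$ defines a multilinear map of skein modules.

The boundary of the exterior $Y$ of $G$ consists of punctured spheres, annuli running along the arcs of $G$ (\emph{tubes}), and possibly tori. Following Myers, call such a manifold \emph{excellent} if it is irreducible and boundary irreducible, and every incompressible annulus or torus in it is boundary parallel. We use three results.
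\begin{itemize}
\item[(K)] \cite[Theorem 1.1]{Kawauchi} Let $a_0\cup\dots\cup a_r$ be a trivial tangle in $D^3$, with $r\ge1$. There are arcs $a_0^*\cup\dots\cup a_r^*$ with the same endpoints whose exterior is hyperbolic with geodesic boundary, hence excellent, with the following property. For each $i$, deleting $a_i$ and $a_i^*$ leaves two tangles related by a diffeomorphism fixing $\partial D^3$.
\item[(M1)] \cite[Theorem 1.1]{Myers} In a compact connected orientable $3$-manifold with no boundary spheres, any nonempty system of disjoint proper arcs is homotopic rel endpoints to one with excellent exterior.
\item[(M2)] \cite[Lemma 2.1]{Myers} Glue two excellent manifolds along a connected boundary subsurface of negative Euler characteristic. If this surface and its complements in the two boundaries are incompressible, then the result is excellent.
\end{itemize}

The next lemma is our main topological tool. Changes that disappear when any one of several strands is removed are familiar from braid commutators; compare \cite{Bigelow,Stanford}.

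\begin{lemma}\label{lem:replace}
Let $G\subset N$ be a template and let $\gamma_1,\dots,\gamma_r$, $r\ge1$, be disjoint curves in $\partial N$, each bounding a disc there that contains exactly two marked points. There is a template $G^*\subset N$ with excellent exterior and the following property. Whenever the balls are filled so that some filling tangle is split along some $\gamma_i$, the framed links obtained from $G$ and $G^*$ are isotopic.
\end{lemma}

\begin{proof}
Join a short subarc $a_0$ of $G$ to each $\gamma_i$ by an arc. By (M1) we may choose these arcs to have excellent exterior $Y_1$ in the exterior of $G$. Let $Q$ be a regular neighbourhood in $N$ of the union of $a_0$, the arcs and the $\gamma_i$. Attaching $2$-handles to $Q$ along all the $\gamma_i$ gives a ball, in which $a_0$ and the cocores $a_1,\dots,a_r$ form a trivial tangle.

Apply (K) to this tangle. The diffeomorphism for $i=0$ lets us assume $a_j^*=a_j$ for all $j\geq1$, so that $a_0^*\subset Q$. Frame $a_0^*$ to have the same self-linking in the ball as $a_0$, and obtain $G^*$ by replacing $a_0$ with $a_0^*$. The exterior of $G^*$ is the union of $Y_1$ and the exterior supplied by (K), glued along a sphere with $2r+2$ holes. No complementary region of this surface in either boundary is a disc, so the incompressibility hypotheses of (M2) hold. Hence the exterior of $G^*$ is excellent.

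Now suppose that $\gamma_i$ bounds a disc missing a filling tangle. The union of $Q$ with a neighbourhood of this disc is a handlebody $Q_i$, namely the exterior in the ball of the arcs $a_j$ with $j\ne0,i$. The $i$th diffeomorphism in (K) preserves these arcs and takes $a_0^*$ to $a_0$. Since it fixes the boundary of the ball, it preserves the self-linking of framed arcs. It can therefore be taken to be the identity on $\partial Q_i$, and it matches the framings of $a_0^*$ and $a_0$. A diffeomorphism of a handlebody fixing the boundary is isotopic to the identity rel boundary, which gives the required isotopy.
\end{proof}

We call $G^*$ a \emph{replacement} of $G$ along the $\gamma_i$. In terms of multilinear maps, the lemma says two things about the difference $G^*-G$:
\begin{itemize}
\item it vanishes when an input is split along one of the $\gamma_i$;
\item its values are orthogonal to every tangle split along one of the $\gamma_i$ on the output sphere.
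\end{itemize}

\begin{remark}\label{rem:cap}
Suppose an arc in a six-pointed sphere joins two marked points and misses the $\gamma_i$. Adding it to $G$ and pushing it into $N$ gives a \emph{capped} template. Carry out the construction above for the capped template. By general position $Q$ can be chosen to miss a short arc joining the cap back to $\partial N$, so the same change makes sense for $G$. We obtain a template $G^*$ with the isotopy property of lemma \ref{lem:replace} whose capped version, rather than $G^*$ itself, has excellent exterior.
\end{remark}

\subsection{Gluing.}
Call a template, or its exterior $Y$, \emph{rigid} if
\begin{itemize}
\item $Y$ is irreducible and the punctured spheres are incompressible;
\item every incompressible torus is boundary parallel, and so is every incompressible annulus with boundary in the punctured spheres.
\end{itemize}
Excellent exteriors are rigid. A tangle is \emph{good} if it is assembled from finitely many rigid templates.

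We need one more piece. Let $X$ be the exterior of the tangle formed by $I$ and a horizontal circle around both strands. It is irreducible, and
\[ \pi_1X=\langle a,b,m\mid [m,ab]=1\rangle\cong\bZ*\bZ^2, \]
where $a$ and $b$ are meridians of the strands. This is an HNN extension of the free group $\langle a,b\rangle$. The group of the four-punctured sphere is the amalgam of $\langle a,b\rangle$ with its conjugate by $m$, so that sphere is incompressible. Every $\bZ^2$ subgroup is conjugate into $\langle m,ab\rangle$, so incompressible tori are boundary parallel.

An incompressible annulus in $X$ bounded by two meridians of the strands is also boundary parallel. Indeed, by homology the two curves belong to the same strand, so they cobound an annulus in $\partial X$. The union of the two annuli is a torus carrying a meridian. It is compressible by the previous paragraph and does not lie in a ball, so it bounds a solid torus. The meridian is primitive in $H_1(X)$, so it runs once around this solid torus.

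\begin{lemma}\label{lem:glue}
Let $M$ be a connected orientable manifold obtained from finitely many rigid exteriors and copies of $X$ by gluing all their punctured spheres in pairs, with no two copies of $X$ glued together. Then the interior of $M$ is hyperbolic of finite volume.
\end{lemma}

\begin{proof}
Let $F$ be the union of the gluing surfaces. The pieces are irreducible and $F$ is incompressible in them, so $M$ is irreducible and $F$ is incompressible in $M$. Let $\Theta$ be an incompressible torus meeting $F$ minimally. If it misses $F$, it is boundary parallel.

Otherwise $F$ cuts $\Theta$ into incompressible annuli, none of them parallel into $F$. Such an annulus in a rigid piece is parallel to an annulus in the boundary of that piece. Since the components of $F$ have negative Euler characteristic, the latter annulus is a single tube together with two collars. Every component of $F$ has a rigid side, so all curves of $\Theta\cap F$ are meridians. The annuli in copies of $X$ are then parallel to tubes as well. Thus $\Theta$ can be moved into a collar of $\partial M$, and is boundary parallel.

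If $M$ were Seifert fibred, $F$ would be horizontal and each piece would be an interval bundle. Each piece would then contain a vertical annulus that is not boundary parallel, contradicting rigidity. Thurston's hyperbolization theorem \cite{Thurston} now applies.
\end{proof}

In particular, the double of a rigid exterior along its punctured spheres is hyperbolic. Conversely, if this double is hyperbolic, then Mostow--Prasad rigidity makes the punctured spheres totally geodesic, and the exterior is rigid.

\section{A Particular Example}\label{Example}

Say that a four-ended tangle has \emph{value} $\xi$ if its class is $I+\xi P$. The simple tangles of \cite{Watson2007}, suitably framed and positioned, are of this form. Let $\sV$ be the set of values of good tangles. Our goal is to show that $0\in\sV$.

Capping the top of a four-ended tangle $S$ and splicing its lower ends into a strand multiplies that strand by a scalar $\epsilon(S)$, where
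\[ \epsilon(I)=1,\qquad \epsilon(E)=\delta,\qquad \epsilon(P)=0. \]
Splicing into a strand of $I$ thus gives a template $S\mapsto\epsilon(S)I$. Let $\tK$ be its replacement along $\eta$ on the output and $\eta$ on the input. The difference kills $E$ and has image orthogonal to $E$, so it takes $P$ to $\nu P$ for some scalar $\nu$. By \eqref{eq:twist},
\[ \tK(H_n)=I+\nu s^nP. \]
This is the effect of twisting a ribbon band, as in Kanenobu's knots \cite{Kanenobu}.

Let $\tD$ be the replacement of the same template along $\eta$ on the output and $\iota$ on the input. Let $\tM$ be the replacement of $(S,S')\mapsto\epsilon(S)\epsilon(S')I$ along $\eta$ on the output and $\iota$ on both inputs. These differences kill $I$, so there are scalars $\nu'$ and $\mu$ with
\[ \tD(H_n)=I+\nu'(s^n-1)P,\qquad \tM(I+\xi P,\,I+\xi'P)=I+\mu\xi\xi'P. \]

The tangles $\tK(H_n)$ and $\tD(H_n)$ are rigid for large $|n|$. To see this, glue $X$ to the input sphere (with a half twist if $n$ is odd) and double along the output sphere. The result is hyperbolic by lemma \ref{lem:glue}. Dehn filling the two circles gives the double of the tangle exterior, which is therefore hyperbolic for large $|n|$ \cite{Thurston}. Hence there is $n_0>0$ such that
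\begin{equation}\label{eq:values}
\nu s^n\in\sV,\quad \nu'(s^n-1)\in\sV\quad(|n|\ge n_0),\qquad \mu\sV\sV\subset\sV.
\end{equation}

We will not need to compute any of these constants: if one of them vanishes, then $0\in\sV$ already. In the remaining case we have a large supply of multipliers. Define
\[ \Phi=\{\pm s^kf \;:\; k\in\bZ,\ f\in R,\ f\sV\subset\sV\}. \]

\begin{lemma}\label{lem:multipliers}
Suppose $0\notin\sV$. Then:
\begin{enumerate}
\item $\Phi$ contains $\pm s^{\pm1}$, omits $0$, and is closed under products and under $f\mapsto\bar f$;
\item $\mu\sV\subset\Phi$;
\item there is $\xi_0\in\sV$ with $\xi_0\Phi\subset\sV$;
\item some element of $\Phi$ vanishes at $s=1$, and for every $z$ on the unit circle some $f\in\Phi$ has $|f(z)|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A tangle of value $\xi$ has class $(1+\xi)I-(\xi/\delta)E$, so $\xi/\delta\in\bZ[A^{\pm1}]$. Its closure by $E$ has bracket $\delta$. In the state sum of a link diagram all exponents of $A$ agree modulo $4$, because changing one smoothing changes the exponent by $2$ and the number of circles by $1$. The states in which the tangle has the matching $I$ contribute $(1+\xi)\delta$. It follows that $\xi\in R$. Mirror images of good tangles are good, so $\sV$ is closed under $\xi\mapsto\bar\xi$. This gives (1).

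By \eqref{eq:values} the constants $\mu,\nu,\nu'$ are nonzero elements of $\bQ(s)$. The class $\delta P=\delta I-E$ has coefficients in $\bZ[A^{\pm1}]$, and hence so does $\tM(\delta P,\delta P)=\mu\delta^2P$. Thus $\mu\delta\in\bZ[A^{\pm1}]$. For $\xi\in\sV$ we get
\[ \mu\xi=(\mu\delta)(\xi/\delta)\in\bZ[A^{\pm1}]\cap\bQ(s)=R, \]
and (2) follows from \eqref{eq:values}.

For (3) take $\xi_0=(\mu\nu)^2\nu'(s^{n_0}-1)$. Since $s^{-n_0}-1=-s^{-n_0}(s^{n_0}-1)$, each $\pm s^k\xi_0$ can be written as
\[ (\mu\nu s^i)(\mu\nu s^j)\,\nu'(s^{\pm n_0}-1)\qquad\text{with } |i|,|j|\ge n_0. \]
This lies in $\sV$.

For (4), let $L$ be the closure of $\tK(I)=I+\nu P$ by $I$. Its bracket is $\delta^2+\nu(\delta^2-1)$. By lemma \ref{lem:replace}, changing the input from $I$ to $E$ turns $L$ into the three-component unlink. The double branched cover of $L$ is therefore surgery on a knot in $\#^2S^1\times S^2$, and has infinite first homology. So the determinant of $L$ is zero. Equivalently, its bracket divided by $\delta$ vanishes where $\delta=0$, and then so does $\nu/\delta$. Hence $\mu\nu s^{n_0}=(\mu\delta)(\nu/\delta)s^{n_0}\in\Phi$ vanishes at $s=1$.

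Finally let $z\ne1$ lie on the unit circle. We have $\mu\nu'(s^n-1)\in\Phi$ for all $n\ge n_0$. Choosing $n$ with $z^n\ne1$ shows that $\mu\nu'$ has no pole at $z$. Choosing $n$ with $z^n$ close to $1$ then gives the required element.
\end{proof}

\section{Construction}\label{Construction}

Number six points cyclically $1,\dots,6$, and write $(ij)$ for the curve enclosing two adjacent points $i$ and $j$. Given a four-ended tangle $S$, let $S^+$ be the six-ended tangle with the top ends of $S$ at $1,2$, its bottom ends at $6,3$, and an extra trivial arc joining $4$ to $5$. Put
\[ u_0=I^+,\qquad u_1=P^+. \]
The matching $u_0$ is split along $(23)$ and $(45)$, and $u_1$ is a combination of matchings split along $(45)$.

There are five crossingless matchings on six points. Each of the four other than $u_0$ is split along $(12)$, $(34)$ or $(56)$. The vectors orthogonal to these four form a \emph{line}; let $u_2$ span it. A \emph{block} with coordinates $(x,y)$ is a six-ended tangle with class
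\[ u_0+xu_1+yu_2. \]
For instance, the replacement of $u_0$ along $(12)$, $(34)$ and $(56)$ is a good block $T_*$ with coordinates $(0,y_*)$.

Joining the ends $3,4$ and $5,6$ of a six-ended tangle $T$ and splicing $1,2$ into a strand multiplies that strand by a scalar $\phi(T)$. We have $\phi(u_0)=1$ and $\phi(u_1)=\phi(u_2)=0$, so $\phi=1$ on blocks. Starting from the template $(T_1,T_2)\mapsto\phi(T_1)\phi(T_2)I$, make three replacements in succession, along the following curves.
\[
\begin{array}{c|ccc}
\text{result}&\text{output}&\text{first input}&\text{second input}\\ \hline
\tA_1&\eta&(23)&(45)\\
\tA_2&\eta&(45)&(23)\\
\tA&\eta&(45)&(45)
\end{array}
\]
In the $i$th step, for $i=1,2$, use remark \ref{rem:cap} with the arc joining $4$ to $5$ on the $i$th input. Then the three templates
\[ (S,T)\mapsto\tA_1(S^+,T),\qquad (T,S)\mapsto\tA_2(T,S^+),\qquad \tA \]
have excellent exteriors.

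Let $T_1$ and $T_2$ be blocks with coordinates $(x_1,y_1)$ and $(x_2,y_2)$. Each of the three differences takes values in the line spanned by $P$. The first kills $u_0$ in the first input, and kills $u_0$ and $u_1$ in the second. It therefore contributes only multiples of $x_1y_2$ and $y_1y_2$. Likewise the second contributes multiples of $y_1x_2$ and $y_1y_2$, and the third a multiple of $y_1y_2$. So there are constants $c_1,c_2,\kappa$ such that
\begin{equation}\label{eq:A}
\tA(T_1,T_2)\text{ has value }\ c_1x_1y_2+c_2y_1x_2+\kappa y_1y_2.
\end{equation}
If $S$ has value $\xi$, then $S^+$ is a block with coordinates $(\xi,0)$. For a block $T$ with coordinates $(x,y)$, the same computation gives
\begin{equation}\label{eq:Ai}
\tA_1(S^+,T)\text{ has value }c_1\xi y,\qquad \tA_2(T,S^+)\text{ has value }c_2\xi y.
\end{equation}

Finally, let $\tB$ be the replacement of the template
\[ (T_1,T_2,S)\mapsto\epsilon(S)\,\tA(T_1,T_2)^+ \]
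along $(12)$, $(34)$ and $(56)$ on the output, $(45)$ on each of the first two inputs, and $\iota$ on the third. The difference takes values in the line spanned by $u_2$. It kills $u_0$ and $u_1$ in the first two inputs, and kills $I$ in the third. So there is a constant $\tau$ such that, when $S$ has value $\xi$, the tangle $\tB(T_1,T_2,S)$ is a block with coordinates
\begin{equation}\label{eq:B}
x=c_1x_1y_2+c_2y_1x_2+\kappa y_1y_2,\qquad y=\tau\xi y_1y_2.
\end{equation}
Provided the denominators are nonzero, this says that
\begin{equation}\label{eq:add}
\frac xy=\frac1{\tau\xi}\left(\kappa+c_1\frac{x_1}{y_1}+c_2\frac{x_2}{y_2}\right).
\end{equation}
Iterating this addition will give the following.

\begin{lemma}\label{lem:zero}
We have $0\in\sV$. That is, there is a good four-ended tangle $J$ with the same class as $I$.
\end{lemma}

\section{Proof}\label{Proof}

The proof of lemma \ref{lem:zero} rests on a statement about Laurent polynomials. It adapts the expansion of an integer in a rational base (cf.\ \cite{AFS}) to a base that is a rational function.

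\begin{lemma}\label{lem:arith}
Let $\Phi\subset R$ satisfy (1) and (4) of lemma \ref{lem:multipliers}, and let $g\in R$. For all large $k$ there are $f_1,\dots,f_{2^k}\in\Phi$ with
\[ \frac1{f_1}+\dots+\frac1{f_{2^k}}=-g^k. \]
\end{lemma}

\begin{proof}
For $p\in R$ let $\|p\|$ be the $L^2$ norm on the unit circle, which is the $\ell^2$ norm of the coefficients. Let $\deg p$ be the largest absolute value of an exponent in $p$, with $\deg 0=0$. Fix $\Gamma\ge2$ with $|g|\le\Gamma$ on the circle.

\smallskip\noindent\emph{The base.} By compactness there are $q_1,\dots,q_r\in\Phi$ and $0<\theta<1$ with $\min_j|q_j|\le\theta$ everywhere on the circle. Choose $m$ so large that $\Lambda=\theta^{-2m}$ satisfies
\[ \Lambda\ge\Gamma,\qquad r^{\log\Gamma/\log\Lambda}\le 3/2, \]
and put $\omega=\sum_j(q_j\bar q_j)^{-m}$. The summands are nonnegative on the circle, so $\omega\ge\Lambda$ there, apart from poles. Write $\omega=\alpha/\beta$ with $\alpha,\beta\in R$ having no common zero on the circle. Then $\alpha$ has no zero on the circle. Below, $C$ and the implied constants depend only on $\alpha$, $\beta$ and $g$.

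\smallskip\noindent\emph{Division.} Given $p\in R$, expand $p/\alpha$ as a Laurent series on the circle. The coefficients of $1/\alpha$ are real and decay exponentially. So the coefficient of $s^j$ in $p/\alpha$ has absolute value less than $1/2$ once $|j|>\deg p+C\log(2+\|p\|)$. Round every coefficient to a nearest integer to obtain $h\in R$, and set
\[ d=p-\alpha h,\qquad p'=\beta h,\qquad\text{so that}\qquad p=d+\omega p'. \]
Since $d=\alpha(p/\alpha-h)$, the coefficients of $d\in R$ are bounded independently of $p$. After enlarging $C$ we also have
\[ \deg d,\ \deg p'\le\deg p+C\log(2+\|p\|),\qquad \|p'\|\le\frac{\|p\|+\|d\|}{\Lambda}. \]

\smallskip\noindent\emph{Iteration.} Start with $p_0=-g^k$ and divide $n=\lceil k\log\Gamma/\log\Lambda\rceil\le k$ times, writing $p_i=d_i+\omega p_{i+1}$. As long as $\|p_i\|\le\Gamma^k$, each step raises the degree by $O(k)$. All degrees are then $O(k^2)$, and so $\|d_i\|=O(k^2)$. Since $\Lambda\ge2$, this in turn gives $\|p_{i+1}\|\le\Gamma^k$ when $k$ is large. By induction these bounds hold at every step, and
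\[ \|p_n\|\le\Lambda^{-n}\Gamma^k+O(k^2)=O(k^2). \]
In the expansion
\[ -g^k=d_0+d_1\omega+\dots+d_{n-1}\omega^{n-1}+p_n\omega^n, \]
each of $d_0,\dots,d_{n-1},p_n$ is therefore a sum of $O(k^4)$ terms $\pm s^j$. The power $\omega^i$ is a sum of $r^i$ reciprocals of elements of $\Phi$, and $r^n\le r(3/2)^k$. Hence $-g^k$ is a sum of $O(k^5(3/2)^k)$ such reciprocals.

\smallskip\noindent\emph{Padding.} It remains to bring the number of terms up to $2^k$. We can add two terms at a time using $1-1=0$. To change the parity, take $f\in\Phi$ with $f(1)=0$. It is a sum of an even number of terms $\pm s^j$, so $f\cdot f^{-1}-1=0$ expresses zero as a sum of a fixed odd number of reciprocals.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:zero}]
Suppose that $0\notin\sV$, and take $\Phi$ and $\xi_0$ from lemma \ref{lem:multipliers}. The operations in \eqref{eq:A}, \eqref{eq:Ai} and \eqref{eq:B} produce good tangles when $S,T,T_1,T_2$ are good. By \eqref{eq:Ai},
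\begin{equation}\label{eq:cy}
c_iy\,\sV\subset\sV\quad\text{for $i=1,2$ and every good block $(x,y)$.}
\end{equation}
So $c_1,c_2\ne0$, and every good block has $y\ne0$. By \eqref{eq:B} it follows that $\tau\neq0$. We may take $u_2$ to have been scaled so that $y_*=1$, and then $c_i\sV\subset\sV$.

Put $b=c_1\mu\xi_0^2$ and $g=\tau b$. For $f\in\Phi$ and $i=1,2$ we have
\[ c_ibf=c_ic_1(\mu\xi_0)(\xi_0f)\in\sV. \]
Applying $\tB$ to two copies of $T_*$ and a good tangle of value $\xi_0$ gives a good block with $y=\tau\xi_0$. So $c_1\tau\xi_0^2\in\sV$ by \eqref{eq:cy}, and $g\in\mu\sV$ is a nonzero element of $R$.

Let $\sE$ be the set of all quantities
\[ \kappa+c_1\frac{x_1}{y_1}+c_2\frac{x_2}{y_2} \]
arising from pairs of good blocks. By \eqref{eq:A}, such a quantity times $y_1y_2$ lies in $\sV$. Hence $0\notin\sE$. Two copies of $T_*$ show that $\kappa\in\sE$.

Let $e_1,e_2\in\sE$ and $f_1,f_2\in\Phi$. Apply $\tB$ to a pair of good blocks realizing $e_i$ and a good tangle of value $c_ibf_i$. By \eqref{eq:add}, the result is a good block with $x/y=e_i/(c_igf_i)$. The two blocks so obtained show that
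\begin{equation}\label{eq:step}
\kappa+\frac1g\left(\frac{e_1}{f_1}+\frac{e_2}{f_2}\right)\in\sE.
\end{equation}

We claim that for all $k\ge1$ and all $f_1,\dots,f_{2^k}\in\Phi$,
\[ \kappa\Bigg(1+g^{-k}\sum_{j=1}^{2^k}\frac1{f_j}\Bigg)\in\sE. \]
For $k=1$ this is \eqref{eq:step} with $e_1=e_2=\kappa$. For the inductive step, split a sum of $2^{k+1}$ reciprocals into halves $\Sigma_1$ and $\Sigma_2$. Since $\Phi=-\Phi$, both
\[ e_1=\kappa(1+g^{-k}\Sigma_1)\quad\text{and}\quad e_2=\kappa(1-g^{-k}\Sigma_2) \]
lie in $\sE$. Then \eqref{eq:step}, with multipliers $1$ and $-1$, shows that $\sE$ contains
\[ \kappa+(e_1-e_2)/g=\kappa\big(1+g^{-k-1}(\Sigma_1+\Sigma_2)\big). \]
This proves the claim. By lemma \ref{lem:arith} the sum in the claim can be made equal to $-g^k$. So $0\in\sE$, a contradiction.
\end{proof}

\section{Examples}\label{Examples}

We first check that the tangle $J$ of lemma \ref{lem:zero} respects orientations. At $A=1$ the bracket of a link with $c$ components has absolute value $2^c$. The closures of $J$ by $E$ and by $I$ have brackets $\delta$ and $\delta^2$, so they have one and two components respectively. Thus $J$ has no closed components and joins its ends as $I$ does.

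Orient the two strands of $J$ oppositely, and let $w$ be the writhe of a diagram realizing its framing. The closure by $E$ is then an oriented knot with Jones polynomial $(-A^3)^{-w}$. The Jones polynomial $V(t)$ of a knot satisfies $V'(1)=0$, so $w=0$. Consequently, substituting $J$ for a pair of oppositely oriented parallel strands in any oriented link preserves the Jones polynomial.

\subsection{Hyperbolic links with a given Jones polynomial.}

\begin{theorem}\label{thm:main}
For every oriented link $L\subset S^3$ there are hyperbolic links of arbitrarily large volume with the same number of components and the same Jones polynomial as $L$. In particular, infinitely many hyperbolic knots have Jones polynomial $1$.
\end{theorem}

\begin{proof}
Remove $m$ disjoint balls, each meeting $L$ in a copy of $I$ with oppositely oriented strands. Replace the resulting template along the curve $\iota$ on the first sphere. By lemma \ref{lem:replace}, filling every ball with $I$ gives $L$ back. So filling every ball with $J$ gives a link $L_m$ with the same number of components and the same Jones polynomial as $L$. Its exterior is a union of rigid pieces, so $L_m$ is hyperbolic by lemma \ref{lem:glue}.

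Agol, Storm and Thurston \cite[Theorem 9.1]{AST} prove that if a finite-volume hyperbolic manifold $M$ is cut along an essential surface $F$, then
\[ \operatorname{vol}(M)\ge\tfrac12v_3\|D(M\backslash\!\backslash F)\|. \]
Here $D$ is the double along the cut, $\|\cdot\|$ is simplicial volume, and $v_3$ is the volume of the regular ideal tetrahedron. Take $F$ to be the union of our punctured spheres. The double of each piece is hyperbolic, so each of the $m$ copies of $J$ contributes a fixed positive amount to the right side. Hence the volume of $L_m$ tends to infinity.
\end{proof}

Mutation preserves volume \cite{Ruberman}, so the links $L_m$ lie in infinitely many mutation classes.

\subsection{Families with identical Khovanov homology.}
The tangle $J$ can be combined with opposite twisting at two sites, as in \cite{Kanenobu,Watson2007}. We use the following theorem of Wang \cite{Wang}, with coefficients in $\bZ/2$. If a knot is a band sum of a split two-component link, then its Khovanov homology is $Kh(K_\#)\oplus U$, where $K_\#$ is the connected sum of the components and $U\neq0$ unless the band is trivial. Adding a full twist to the band fixes the first summand and shifts the bigrading of $U$ by $\pm(2,4)$, according to the handedness of the twist.

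\begin{theorem}\label{thm:kh}
For every knot $K$ there are knots $K_{m,n}$, $m,n\in\bZ$, all with the Jones polynomial of $K$, such that:
\begin{enumerate}
\item $K_{m,n}$ is hyperbolic when $|m|$ and $|n|$ are large, and infinitely many of the knots $K_{m,-m}$ are distinct;
\item $Kh(K_{m,n};\bZ/2)\cong Kh(K_{m',n'};\bZ/2)$ if and only if $m+n=m'+n'$.
\end{enumerate}
\end{theorem}

\begin{proof}
Make a template from $K$ by splicing in two capped four-ended inputs, as in section \ref{Example}, and removing a third ball that meets $K$ in a copy of $I$ with oppositely oriented strands. Replace it along $\eta$ on the first two spheres and $\iota$ on the third. Let $K_{m,n}$ be the filling by $H_{2m}$, $H_{2n}$ and $J$. With $I$ in place of $J$ we would get $K$, so $K_{m,n}$ is a knot with the Jones polynomial of $K$.

Putting copies of $X$ in place of the twist tangles gives a hyperbolic manifold by lemma \ref{lem:glue}. The exteriors of the $K_{m,n}$ are Dehn fillings of it. For large $|m|$ and $|n|$ they are hyperbolic, and the filling cores are geodesics with lengths tending to zero \cite{Thurston}. This gives (1).

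Let $K'$ be $K$ with $J$ substituted in the third ball. By lemma \ref{lem:replace}, putting $E$ in either of the first two balls gives the split union of $K'$ and an unknot. So $K_{m,n}$ is a band sum of this link in two ways, and $m$ and $n$ count full twists in the two bands. By Wang's theorem, $Kh(K_{m,n})$ is the sum of $Kh(K')$ and a fixed bigraded space $U$ shifted by $\pm(m+n)(2,4)$. By (1) some $K_{m,n}$ differs from $K'$, so $U\ne0$. This gives (2).
\end{proof}

\subsection{Other three-manifolds.}
Lemmas \ref{lem:replace} and \ref{lem:glue} do not use that the ambient manifold is $S^3$. Moreover $J$ and $I$ have the same class over $\bZ[A^{\pm1}]$, since the skein module of a ball is free. The proof of theorem \ref{thm:main} therefore applies to any nonempty framed link in a closed connected oriented $3$-manifold. Its class in the Kauffman bracket skein module is represented by hyperbolic links of arbitrarily large volume.

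\section{A Remark on Other Polynomials}\label{Remark}

The proof gives existence only. The templates come from (K) and (M1), their constants are never computed, and we obtain no diagram or crossing number estimate for a knot with trivial polynomial.

The step most particular to the Jones polynomial is the dimension count in section \ref{Construction}. Three disjoint curves cut the five-dimensional skein module down to a line, and this is why \eqref{eq:add} is a relation between scalars. For the Kauffman polynomial and the higher coloured Jones polynomials the corresponding space has larger dimension, and our argument does not apply. We do not know whether the Kauffman polynomial, or some finite set of coloured Jones polynomials, detects the unknot.

\end{document}
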